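\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ar}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Convex ancient volume-preserving flows]{Symmetry and existence of convex ancient solutions of volume-preserving mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the backward limits of closed convex ancient solutions of volume-preserving mean curvature flow in $\R^{n+1}$. Every such solution, other than a stationary sphere, collapses onto a $k$-dimensional affine subspace as $t\to-\infty$ and is rotationally symmetric about that subspace. The dimensions that occur are exactly $1\le k\le (n+1)/2$. We assume no pinching, noncollapsing or curvature bound. We also find the sharp minimal growth rate of the diameter for each $k$.

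For $n\ge2$ and each admissible $k$ we construct an infinite-dimensional family of solutions, parametrized by positive ancient solutions of the heat equation on $\R^k$. In $\R^3$, all convex ancient solutions are surfaces of revolution. The diameter of a nonspherical one grows at least like $|t|^2$, and it can grow like any larger power of $|t|$, or exponentially.
\end{abstract}

\maketitle

\section{Introduction and main results}

A family of closed embedded hypersurfaces $M_t=X(M,t)\subset\R^{n+1}$ moves by volume-preserving mean curvature flow if
\begin{equation}\label{flow}
\partial_tX=(h(t)-H)\nu,\qquad h(t)=\frac1{|M_t|}\int_{M_t}H\,d\mu_t,
\end{equation}
where $\nu$ is the outward unit normal and $H$ is the sum of the principal curvatures. By the theorems of Gage \cite{Gage} for $n=1$ and Huisken \cite{Hu87} for $n\ge2$, a convex solution exists for all positive times and converges to a round sphere. The complete convex orbits of the flow are therefore its convex \emph{ancient} solutions, those defined for all negative times. A basic problem is to decide whether there are any besides spheres, and to describe them. In the plane, a noncircular example was recently found by Ye and Wang \cite{YeWang}.

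In this paper we treat all dimensions. We identify the possible limits as $t\to-\infty$, we prove that each solution is rotationally symmetric about its limit, and we show that for $n\ge2$ every possible limit is shared by infinitely many solutions.

We write $\Omega_t$ for the compact convex body bounded by $M_t$, and we always rescale so that $\operatorname{vol}(\Omega_t)=1$. The expression $t\ll0$ means ``for all sufficiently negative $t$'', and $a\asymp b$ means that $a/b$ lies between two positive constants.

\begin{thm}\label{thm:main}
Let $n\ge1$, and let $M_t\subset\R^{n+1}$ be a closed convex ancient solution of \eqref{flow} which is not a stationary sphere. There is an affine subspace $V$, of dimension $k$ and codimension $m=n+1-k$, with the following properties.
\begin{enumerate}
\item[{\rm(a)}] Every $M_t$ is invariant under the group $O(m)$ of isometries fixing $V$ pointwise.
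\item[{\rm(b)}] We have $\max_{M_t}\dist(\cdot,V)\to0$ as $t\to-\infty$, and each bounded subset of $V$ lies in $\Omega_t$ for $t\ll0$.
\item[{\rm(c)}] The dimension satisfies $1\le k\le (n+1)/2$, that is, $1\le k\le m$.
\item[{\rm(d)}] Given $o\in V$, for $t\ll0$ the body $\Omega_t$ contains the ball of $V$ with centre $o$ and radius
\[
c\,|t|^{m/(m-k)}\quad\text{if }k<m,\qquad\qquad e^{c|t|}\quad\text{if }k=m,
\]
where $c=c(n)>0$.
\end{enumerate}
\end{thm}

The subspace $V$ is determined by (b), and we call it the \emph{axis} of the solution. By (c), no solution collapses onto a hyperplane when $n\ge2$.

Our second result shows that all dimensions allowed by (c) occur. Let $\mathcal F_k$ be the set of continuous functions $f:\R^k\to[\frac12,1]$ such that $f(\xi)=1$ for $|\xi|\ge\frac12$.

\begin{thm}[Existence and nonuniqueness]\label{thm:family}
Let $n\ge2$ and $1\le k\le m=n+1-k$. Set $\alpha=k/m$, and fix $p$ with $\max\{1,2\alpha\}\le p\le1+\alpha$. To each $f\in\mathcal F_k$ one can assign a closed convex ancient solution $M^f_t\subset\R^k\times\R^m$ of \eqref{flow} so that the following hold.
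\begin{enumerate}
\item[{\rm(a)}] The axis of $M^f_t$ is $\R^k\times\{0\}$.
\item[{\rm(b)}] For $t\ll0$, the diameter $d(t)$ of $M^f_t$ satisfies
\[
\begin{cases}
d(t)\asymp|t|^{1/(p-2\alpha)}&\text{if }p>2\alpha,\\
\log d(t)\asymp|t|&\text{if }p=2\alpha<2,\\
\log d(t)\le Ct^2&\text{if }p=2\alpha=2.
\end{cases}
\]
\item[{\rm(c)}] If $\Phi$ is an isometry and $\Phi(M^f_t)=M^g_{t+\tau}$ for all $t$, then $\tau=0$ and $\Phi=(O,O')\in O(k)\times O(m)$, with $f=g\circ O$.
\end{enumerate}
\end{thm}

The family is thus infinite-dimensional modulo the invariances of the equation. If $f$ has no orthogonal symmetry, the symmetry group of the solution is exactly $O(m)$, so Theorem~\ref{thm:main}(a) cannot be improved. For $k<m$, the choice $p=1+\alpha$ attains the rate in Theorem~\ref{thm:main}(d). The borderline rate is attained by a different construction.

\begin{thm}[The borderline dimension]\label{thm:border}
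If $n+1=2k\ge4$, there is an $O(k)\times O(k)$-invariant closed convex ancient solution of \eqref{flow} with a $k$-dimensional axis and with $\log\diam M_t\asymp|t|$ for $t\ll0$.
\end{thm}

For surfaces, the first two theorems give the following picture.

\begin{cor}
Every closed convex ancient solution of \eqref{flow} in $\R^3$ is rotationally symmetric about a fixed line. Unless it is a stationary sphere, $\diam M_t\ge c|t|^2$ for $t\ll0$. Each rate $\diam M_t\asymp|t|^\gamma$ with $\gamma\ge2$, and also exponential growth, is realized by an infinite-dimensional family of solutions.
\end{cor}

We do not claim that these constructions produce every convex ancient solution.

\subsection*{Relation to previous work}

Convex ancient solutions of the unconstrained flow have been studied extensively. Closed curves were classified by Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS}. In higher dimensions we mention the structure theory of Wang \cite{Wang}, the characterizations of the sphere by Huisken and Sinestrari \cite{HS}, the construction and classification of ancient ovals \cite{HH,ADS,BL}, and the ancient pancake of Bourni, Langford and Tinaglia \cite{BLT}, which exists in every dimension. Much of this theory uses the differential Harnack inequality and comparison between two solutions. These tools do not carry over to \eqref{flow}, where each solution has its own forcing term.

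For the constrained flow, the results we know of concern curves. Cernomazov \cite{Cer} classified the immersed homothetic shrinkers, which have zero signed area unless they are circles. Ye and Wang \cite{YeWang} obtained a noncircular convex eternal solution as a limit of flows of thin ellipses. They also proved that the length of any such solution grows at least exponentially as $t\to-\infty$. Their paper is the closest to ours, and it provides the example for $n=k=1$. To our knowledge, no nonspherical example was known for $n\ge2$, and no symmetry theorem was known in any dimension. The main new difficulty for $n\ge2$ is that the middle of a long body resembles a cylinder rather than a pair of parallel lines. A cylinder of radius $r$ is unstable on the time scale $r^2$, and here $r\to0$.

The reflection method for support functions is due to Chow and Gulliver \cite{CG}, and McCoy \cite{McCoy} applied it to constrained flows. Cabezas-Rivas and Sinestrari \cite{CRS} use the persistence of a reflection threshold under \eqref{flow} to prove $C^1$-stability of spheres. The idea of starting the reflection at $t=-\infty$ appears in \cite{BIS,BLT,RS}. Hamel and Nadirashvili \cite{HN} built infinite-dimensional families of entire solutions of the Fisher--KPP equation by superposing fronts according to a measure; see also \cite{MRR} for travelling graphs with constant forcing. We adapt their idea to a problem where the growth rate of the instability is unbounded and is itself an unknown.

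\subsection*{Strategy of the proof}

A nonspherical solution becomes thin as $t\to-\infty$. If it lies within distance $\eps$ of a subspace at one time, it has a reflection property with threshold $\eps$ in all normal directions. This threshold is preserved however large $h$ is. Letting $\eps\to0$ gives exact symmetry about a fixed subspace.

Let $r(t)$ be the thickness of the body. We show that $h$ exceeds the mean curvature $(m-1)/r$ of the enclosing cylinder by at most $\delta/r$ and an error controlled by the decrease of area. A round cap closing that cylinder has mean curvature $m/r$. The gap forces the ends of the body to recede with speed at least $c/r$. Since the volume is fixed, this leads to a differential inequality that has no ancient solution when $k>m$.

For Theorem~\ref{thm:family} we trap approximating solutions between two explicit barriers built from a caloric function. The barriers depend on $h$, and in turn they determine $h$ accurately enough to close a continuity argument. The caloric function can then be recovered from the limit solution. For Theorem~\ref{thm:border} we use a preserved lower bound for the slope of the profile curve.

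\subsection*{Organization of the paper}

Section~\ref{sec:prelim} contains preliminary material. We prove the symmetry in Section~\ref{sec:sym} and complete Theorem~\ref{thm:main} in Section~\ref{sec:ends}. Theorems~\ref{thm:family} and~\ref{thm:border} are proved in Sections~\ref{sec:family} and~\ref{sec:border}.

\section{Notation and preliminary results}\label{sec:prelim}

All hypersurfaces are smooth. We denote the Weingarten operator by $A$ and the area by $\Ar(t)=|M_t|$. The closed ball of radius $R$ about $0\in\R^j$ is $B^j_R$. Along \eqref{flow} one has $\Ar'=-\int(H-h)^2d\mu_t$ and
\begin{equation}\label{evol}
\begin{gathered}
(\partial_t-\Delta)A=|A|^2A-hA^2,\qquad(\partial_t-\Delta)\nu=|A|^2\nu,\\
(\partial_t-\Delta)\langle X,\nu\rangle=h-2H+|A|^2\langle X,\nu\rangle.
\end{gathered}
\end{equation}
A closed hypersurface has a point where $A>0$. The strong maximum principle \cite{Ham} therefore shows that a convex solution is strictly convex after its initial time. In particular, the convergence theorems of \cite{Gage,Hu87} apply to all convex initial data.

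We use some standard facts on convex bodies; see \cite{Sch}. If $\Omega\subset\R^{n+1}$ has volume one, its inradius lies between $1/|\partial\Omega|$ and $(n+1)/|\partial\Omega|$, and its diameter is bounded in terms of $|\partial\Omega|$. The least width of a convex body is at most a dimensional constant times its inradius. The intrinsic volumes $\mathcal V_j$ are monotone under inclusion, are homogeneous of degree $j$, and satisfy
\[
\mathcal V_j(\Omega'\times\Omega'')=\sum_i\mathcal V_i(\Omega')\mathcal V_{j-i}(\Omega'').
\]
For smooth bodies in $\R^{n+1}$ we have $|\partial\Omega|=2\mathcal V_n$ and $\int H\,d\mu=2\pi\mathcal V_{n-1}$.

For example, let $Z=B^k_L\times B^m_R$ with $m\ge2$, $R\le\delta L$ and $\delta\le\frac12$. In the sums for $\mathcal V_n(Z)$ and $\mathcal V_{n-1}(Z)$, the terms with $i<k$ are $O(\delta)$ times the term with $i=k$. Hence the average mean curvature $h$ of $\partial\Omega$ satisfies
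\begin{equation}\label{product}
|hR-(m-1)|\le C(n)\delta\qquad\text{if }(1-\delta)Z\subset\Omega\subset(1+\delta)Z.
\end{equation}

\begin{lemma}[Curvature estimates and compactness]\label{lem:compact}\leavevmode
\begin{enumerate}
\item[{\rm(a)}] If a convex solution has diameter at most $d$ on $[t_0-1,t_0]$, then $|\nabla^iA|\le C(n,i,d)$ on $M_{t_0}$ for all $i\ge0$.
\item[{\rm(b)}] Consider convex solutions defined on $[t_j,0]$, with $t_j\to-\infty$. Suppose that on each bounded time interval they lie in a ball independent of $j$. Then a subsequence converges smoothly to a convex ancient solution.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the argument of Tso \cite{Tso}. By the facts above, $0<h\le C(n,d)$ and the inradius is at least $2a$ for some $a=a(n,d)\in(0,1)$. Put $t_1=t_0-a^2/(2n)$ and choose the origin so that $B_{2a}\subset\Omega_{t_1}$. Comparison with a shrinking sphere gives $B_{3a/2}\subset\Omega_t$ on $[t_1,t_0]$, so $q=\langle X,\nu\rangle-a\in[a/2,d]$. By \eqref{evol}, $Z=H/q$ satisfies
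\[
(\partial_t-\Delta)Z-\frac2q\langle\nabla q,\nabla Z\rangle=2Z^2-\frac{aZ+h}{q}|A|^2-\frac hqZ\le2Z^2-\frac{a^2}{2n}Z^3.
\]
Thus $|A|\le H\le C(n,d)$ on the second half of $[t_1,t_0]$. Since $h$ is bounded and spatially constant, the usual interior estimates \cite{EH,Hu87} give (a). The equation then bounds all time derivatives, and (b) follows from the Arzel\`a--Ascoli theorem.
\end{proof}

Once a solution is given, we may treat $h(t)$ as a prescribed function and use the ordinary comparison principle. Suppose that $\{F(\cdot,t)\le0\}$ is compact and $DF\ne0$ on $\{F=0\}$. Set $N=DF/|DF|$ and
\begin{equation}\label{Q}
\mathcal QF=\partial_tF+h|DF|-\Delta F+D^2F(N,N),
\end{equation}
with Euclidean derivatives. The hypersurface $\{F=0\}$ has outward velocity $h-\operatorname{div}N-\mathcal QF/|DF|$. Therefore the inclusion $\Omega_t\subset\{F\le0\}$ is preserved if $\mathcal QF\le0$ on $\{F=0\}$, and the opposite inclusion is preserved if $\mathcal QF\ge0$ there.

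\section{Rotational symmetry via Alexandrov reflection}\label{sec:sym}

In this section and the next, $M_t$ is a convex ancient solution other than a stationary sphere. Its support function is $u(v,t)=\max_{X\in\Omega_t}\langle X,v\rangle$, for $v\in\mathbb S^n$.

\begin{lemma}[Backward degeneration]\label{lem:area}
We have $\Ar(t)\to\infty$ as $t\to-\infty$. Hence the inradius of $\Omega_t$ tends to zero.
\end{lemma}

\begin{proof}
Otherwise the monotone function $\Ar$ is bounded, and so is the diameter. There are then times $t_j\to-\infty$ at which $\int(H-h)^2d\mu\to0$. By Lemma~\ref{lem:compact}(a), translates of $M_{t_j}$ subconverge smoothly to a closed convex hypersurface of constant mean curvature, which is a sphere. By monotonicity, no $M_t$ has greater area than this sphere. The equality case of the isoperimetric inequality shows that all $M_t$ are spheres. Then $H\equiv h$ and the solution is stationary.
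\end{proof}

The next lemma is the reflection principle of \cite{CG}; compare \cite{McCoy} and \cite[Theorem~2.3]{CRS}. For $e\in\mathbb S^n$, write $v^e=v-2\langle v,e\rangle e$.

\begin{lemma}[Preservation of the reflection threshold]\label{lem:reflect}
If $\Omega_{t_0}\subset\{\langle X,e\rangle\le\lambda\}$, then
\[
u(v,t)\le u(v^e,t)+2\lambda\langle v,e\rangle\qquad\text{whenever }\langle v,e\rangle\ge0\text{ and }t\ge t_0.
\]
\end{lemma}

\begin{proof}
The right-hand side is the support function of the reflection of $\Omega_t$ in $\{\langle X,e\rangle=\lambda\}$. So both sides solve the parabolic equation
\[
\partial_tu=h(t)-\operatorname{tr}\bigl((\nabla^2_{\mathbb S^n}u+u\,\mathrm{Id})^{-1}\bigr)
\]
with the same $h$. They agree on the boundary of the hemisphere. At $t_0$ the inequality follows from $\langle X,v\rangle=\langle X,v^e\rangle+2\langle v,e\rangle\langle X,e\rangle$. We conclude by the maximum principle.
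\end{proof}

For $1\le i\le n+1$, define
\[
d_i(t)=\inf\Bigl\{\max_{\Omega_t}\dist(\cdot,\Pi):\ \Pi\text{ an affine subspace of codimension }i\Bigr\}.
\]
Lemma~\ref{lem:area} gives $d_1\to0$ as $t\to-\infty$, while the volume constraint gives $d_{n+1}\ge c(n)$. Let $m$ be the largest $i$ with $\liminf_{t\to-\infty}d_i(t)=0$, and put $k=n+1-m$. Then $1\le m,k\le n$.

\begin{prop}[Existence of the axis]\label{prop:sym}
There is an affine subspace $V$ of codimension $m$ for which Theorem~\ref{thm:main}{\rm(a)} holds.
\end{prop}

\begin{proof}
Choose $t_j\to-\infty$, $\eps_j\to0$, linear subspaces $V_j$ of codimension $m$, and points $o_j\in V_j^\perp$ such that $\Omega_{t_j}$ lies within distance $\eps_j$ of $o_j+V_j$. For every unit vector $e\in V_j^\perp$, Lemma~\ref{lem:reflect} gives
\begin{equation}\label{threshold}
u(v,t)\le u(v^e,t)+2(\langle o_j,e\rangle+\eps_j)\langle v,e\rangle\qquad\text{if }\langle v,e\rangle\ge0,\ t\ge t_j.
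\end{equation}
If $o_j\ne0$, take $t=0$ and $v=e=-o_j/|o_j|$. This yields $|o_j|\le\eps_j+\max|u(\cdot,0)|$. After passing to a subsequence, $o_j\to o$ and $V_j\to V_\infty$. Set $V=o+V_\infty$ and move the origin to $o$.

Any unit vector $e\perp V$ is a limit of unit vectors $e_j\in V_j^\perp$. Passing to the limit in \eqref{threshold}, we obtain $u(v,t)\le u(v^e,t)$ for all $t$ whenever $\langle v,e\rangle>0$. Replacing $(v,e)$ by $(v^e,-e)$ gives the reverse inequality. Hence $\Omega_t$ is symmetric in every hyperplane containing $V$, and these reflections generate $O(m)$.
\end{proof}

We use coordinates $(x,y)\in\R^k\times\R^m$ in which $V=\R^k\times\{0\}$. Then
\[
\Omega_t=\{(x,y):x\in D_t,\ |y|\le\rho(x,t)\},
\]
where $D_t\subset\R^k$ is a convex body and $\rho(\cdot,t)$ is concave. By strict convexity, $\rho$ vanishes on $\partial D_t$. It is smooth and positive in the interior. Let $r(t)=\max\rho(\cdot,t)$ and let $b(t)$ be the inradius of $D_t$.

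Since $r(t)=u(e,t)$ for any unit $e\perp V$, the function $r$ is smooth. At a point with $|y|=r$, at least $m-1$ principal curvatures equal $1/r$. Thus
\begin{equation}\label{rprime}
r'\le h-\frac{m-1}{r}.
\end{equation}
This holds for every strictly convex $O(m)$-invariant solution, ancient or not.

\begin{lemma}[Collapse onto the axis]\label{lem:thin}
As $t\to-\infty$, we have $r\to0$ and $\liminf b>0$. Moreover, whenever $r\le b$,
\begin{equation}\label{sizes}
r^m|D_t|\asymp1,\qquad r\Ar\asymp1,
\end{equation}
with constants depending only on $n$.
\end{lemma}

\begin{proof}
The body contains translates of $B^k_b\times\{0\}$ and of $\{0\}\times B^m_r$, hence a translate of $B^k_{b/2}\times B^m_{r/2}$. So its inradius lies between $\frac12\min\{r,b\}$ and $r$, and $\min\{r,b\}\to0$. On the other hand, $d_{m+1}\le r+Cb$. By the choice of $m$, we have $\liminf\max\{r,b\}>0$. By continuity, one of $r,b$ tends to zero and the other has positive lower limit.

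In the notation of the previous proof, $\Omega_{t_j}$ contains a segment of length $2r(t_j)$ parallel to $e$. It also lies in a slab of width $2\eps_j$ normal to $e_j$. Hence $r(t_j)\to0$, which decides the alternative.

The second relation in \eqref{sizes} follows from the bounds on the inradius. For the first, let $\rho(x_0,t)=r$. Then $\rho\le r$ on $D_t$, and $\rho\ge r/2$ on $\frac12(x_0+D_t)$.
\end{proof}

\section{Control of the nonlocal term and the dimension bound}\label{sec:ends}

Convexity alone does not force $h$ to be close to $(m-1)/r$, as one sees from a long thin cone. The next lemma bounds the excess in terms of the decrease of area. Put $\sigma=1/\Ar$, so that $\sigma'\ge0$.

\begin{lemma}[Upper bound for the nonlocal term]\label{lem:h}
For every $\delta>0$ there is $C_\delta=C(n,\delta)$ such that
\[
h\le\frac{m-1+\delta}{r}+C_\delta\,\sigma'\qquad\text{for }t\ll0.
\]
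\end{lemma}

\begin{proof}
Fix $t$ with $r\le b$, a point $x_0$ with $\rho(x_0,t)=r$, and $\eta\in(0,\frac12)$. The set $D'=x_0+\eta(D_t-x_0)$ lies in the interior of $D_t$. By concavity, $\rho\ge(1-\eta)r$ on $D'$. The inradius of $D'$ is $\eta b$, so $|\partial D'|\le k|D'|/(\eta b)$. With $W=\sqrt{1+|D\rho|^2}$, the mean curvature is
\[
H=\frac{m-1}{\rho W}-\operatorname{div}\frac{D\rho}{W}.
\]
The divergence theorem therefore gives
\[
\frac1{|D'|}\int_{D'}H\,dx\le\frac{m-1}{(1-\eta)r}+\frac{k}{\eta b}.
\]
For functions of $x$, the area element is $|\mathbb S^{m-1}|\rho^{m-1}W\,dx$. Using \eqref{sizes}, we obtain
\[
\frac1{|D'|}\int_{D'}(H-h)^2dx\le\frac{C\,(-\Ar')}{r^{m-1}\eta^k|D_t|}\le C\eta^{-k}\,r\,(-\Ar')\le C\eta^{-k}\frac{\sigma'}{r}.
\]
Now average the inequality $h\le H+\frac\eta r+\frac r\eta(H-h)^2$ over $D'$. This gives
\[
h\le\frac1r\Bigl(\frac{m-1}{1-\eta}+\eta+\frac{kr}{\eta b}\Bigr)+C\eta^{-k-1}\sigma'.
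\]
We choose $\eta$ small in terms of $\delta$, and recall that $r/b\to0$.
\end{proof}

\begin{prop}[Recession of the ends]\label{prop:ends}
There are $t_0$ and $C$ such that, for all unit vectors $e\in V$ and all $t\le t_0$,
\[
u(e,t)\ge\frac14G(t)-C,\qquad\text{where}\quad G(t)=\int_t^{t_0}\frac{d\tau}{r(\tau)}.
\]
\end{prop}

\begin{proof}
Take $\delta=1/(16m)$, and choose $t_0$ so that Lemma~\ref{lem:h} applies for $t\le t_0$. Set $E=\delta/r+C_\delta\sigma'$. By that lemma and \eqref{rprime},
\[
h\le\frac{m-1}r+E,\qquad r'\le E.
\]
Let $\varrho=\frac{2m}{2m-1}r$, so that $\varrho'\le2E$. On $\{|y|<\varrho\}$ define
\[
F(x,y,t)=\langle x,e\rangle-\sqrt{\varrho^2-|y|^2}+2m\varrho,
\]
and let $\ell(t)=\max_{M_t}F$. On $\Omega_t$ we have
\[
|DF|=\frac{\varrho}{\sqrt{\varrho^2-|y|^2}}\in[1,2m],\qquad\partial_tF=(2m-|DF|)\varrho'.
\]
The function $F$ is convex in $(x,y)$. Its level sets are open halves of cylinders $\R^{k-1}\times\mathbb S^m_\varrho$. At a point where $\ell$ is attained, $M_t$ touches such a level set from inside. There $\nu=DF/|DF|$ and $H\ge m/\varrho=(m-\frac12)/r$. The function $\ell$ is locally Lipschitz, and for almost every $t\le t_0$,
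\[
\ell'\le|DF|\Bigl(E-\frac1{2r}\Bigr)+2(2m-|DF|)E\le-\frac1{2r}+4mE=-\frac1{4r}+4mC_\delta\sigma'.
\]
Integration gives $\ell(t)\ge\ell(t_0)+\frac14G(t)-4mC_\delta\sigma(t_0)$. Since $u(e,t)\le\ell(t)\le u(e,t)+4mr(t)$ and $r$ is bounded for $t\le t_0$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) is Proposition~\ref{prop:sym}. Since $r\to0$, we have $G\to\infty$ as $t\to-\infty$. The support function of $D_t$ is the restriction of $u$ to $V$. By Proposition~\ref{prop:ends}, $D_t$ contains the ball of radius $G/5$ about any given point for $t\ll0$. Together with Lemma~\ref{lem:thin}, this proves (b).

By \eqref{sizes} we now have $r^mG^k\le C(n)$. Equivalently,
\[
-G'\ge c(n)\,G^{k/m}\qquad\text{for }t\ll0.
\]
If $k>m$, the positive function $G^{1-k/m}$ has derivative bounded below by a positive constant on a half-line $(-\infty,t_1]$. This is impossible, and (c) follows. If $k\le m$, integrating the same inequality gives (d).
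\end{proof}

\section{An infinite-dimensional family of solutions}\label{sec:family}

Fix $n,k,p$ as in Theorem~\ref{thm:family}. Note that $m\ge2$ and $1\le p\le2$. Constants in this section may depend on $n,k,p$.

\subsection{Caloric functions on the axis}

Let $\omega$ be the probability density on $\R^k$ proportional to $\exp(-|\xi|^\beta)$, where $\beta=p/(p-1)\ge2$. If $p=1$, let $\omega$ be the uniform density on the unit ball instead. For $f\in\mathcal F_k$ and a number $\eps\in(0,1)$ to be chosen, set
\[
\psi_f(x,t)=\int_{\R^k}e^{\eps\langle\xi,x\rangle+\eps^2|\xi|^2t}f(\xi)\omega(\xi)\,d\xi,\qquad t\le0.
\]
This is a positive solution of the heat equation, and $\log\psi_f$ is convex in $(x,t)$. Moreover,
\begin{equation}\label{psi-basic}
|D\psi_f|^2\le\psi_f\Delta\psi_f,\qquad0<D^2\psi_f\le(\Delta\psi_f)\,\mathrm{Id},\qquad\tfrac12\psi_1\le\psi_f\le\psi_1.
\end{equation}
Here $\psi_1$ corresponds to $f\equiv1$. It is radial, and $\psi_1(0,t)\le1$.

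\begin{lemma}[Estimates for the caloric function]\label{lem:psi}
Write $\zeta=\eps|x|$. There are $C,\vartheta_0>0$, independent of $\eps$ and $f$, such that for $t\le0$ and $0<\vartheta\le\vartheta_0$:
\begin{enumerate}
\item[{\rm(a)}] $\log\psi_1\le C(1+\zeta^p)$;
\item[{\rm(b)}] $\log\psi_1\ge\frac\vartheta2\zeta^p-C(1+|t|)-C\vartheta^2|t|\,\zeta^{2p-2}$;
\item[{\rm(c)}] $\Delta\psi_f\le C\eps^2(1+\zeta)^{2p-2}\psi_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p=1$, parts (a) and (c) are immediate because $|\xi|\le1$. For $p>1$, part (a) follows from Young's inequality $\zeta|\xi|\le\frac12|\xi|^\beta+C\zeta^p$.

For (c) it suffices to consider $f\equiv1$. The ratio $\Delta\psi_1/\psi_1=\partial_t\log\psi_1$ is nondecreasing in $t$, so we may take $t=0$. The region $|\xi|\le(2\zeta)^{p-1}$ contributes at most $\eps^2(2\zeta)^{2p-2}\psi_1$ to $\Delta\psi_1$. On its complement $\zeta|\xi|\le\frac12|\xi|^\beta$, so the complement contributes at most $C\eps^2$. Finally, $\psi_1(x,0)\ge1$ by Jensen's inequality.

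For (b), take $\vartheta_0\le\frac12$ and $x\ne0$. Restrict the integral to the ball of radius $\frac12$ centred at $\vartheta\zeta^{p-1}x/|x|$. On this ball,
\[
|\xi|^2\le C(1+\vartheta^2\zeta^{2p-2}),\qquad-\log\omega\le C(1+\vartheta^2\zeta^p),
\]
and the mean of $e^{\eps\langle\xi,x\rangle}$ is at least $e^{\vartheta\zeta^p}$. This proves (b) when $\vartheta_0$ is small.
\end{proof}

For $S>0$ and $t\le0$, let $L=L(S,t)$ be the radius of the ball $\{\psi_1(\cdot,t)\le e^S\}$. It depends continuously on $(S,t)$. Convexity of $\log\psi_1$ along rays gives, for $\delta\in(0,1)$,
\begin{equation}\label{front}
\begin{aligned}
e^{-S}\psi_f&\le e^{-\delta S}&&\text{if }|x|\le(1-\delta)L,\\
e^{-S}\psi_f&\ge\tfrac12e^{\delta S}&&\text{if }|x|\ge(1+\delta)L.
\end{aligned}
\end{equation}
Apply Lemma~\ref{lem:psi}(a), and then (b) with $\vartheta=c/(1+|t|)$ for a small $c$, using $\zeta^{2p-2}\le1+\zeta^p$. We find
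\begin{equation}\label{SL}
S\le C(1+L^p),\qquad L^p\le C\eps^{-p}(1+|t|)(S+1+|t|).
\end{equation}

\subsection{Barriers for the approximating flows}

Given $t_*<0$ and $S_0>0$, choose $R_0$ so that
\[
\Omega_{t_*}=\bigl\{(x,y):|y|^2\le R_0^2\bigl(1-e^{-S_0}\psi_f(x,t_*)\bigr)\bigr\}
\]
has volume one. This body is smooth, strictly convex and $O(m)$-invariant. Let $\Omega_t$ be its evolution by \eqref{flow}, with nonlocal term $h(t)$. Define $R(t)$ and $S(t)$ by
\begin{equation}\label{ode}
R'=h-\frac{m-1}R,\qquad S'=-a,\qquad a:=\frac{2(m-1)-hR}{R^2},
\end{equation}
with initial values $R_0$ and $S_0$ at $t_*$. Comparison with \eqref{rprime} gives $R\ge r>0$, so these functions exist on $[t_*,0]$. The function $z=e^{-S}\psi_f$ satisfies $\partial_tz-\Delta z=az$. Put $K=2m+3$ and $\eta=1/(K+1)\le\frac18$, and define
\[
\Omega_t^+=\bigl\{|y|^2\le R^2(1-z)\bigr\},\qquad
\Omega_t^-=\Bigl\{z\le\eta,\ |y|^2\le R^2\Bigl(1-\frac{z}{1-Kz}\Bigr)\Bigr\}.
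\]

\begin{lemma}[Inner and outer barriers]\label{lem:barrier}
Suppose that on some time interval $z(0,t)<\eta$ and
\begin{equation}\label{hyp}
|hR-(m-1)|\le\tfrac14,\qquad R^2\Delta z\le\eta^2z\quad\text{on }\{z\le1\}.
\end{equation}
Then the inclusions $\Omega^-_t\subset\Omega_t\subset\Omega_t^+$ are preserved on that interval.
\end{lemma}

\begin{proof}
Both barriers have the form $\{F\le0\}$, where $F=|y|^2-R^2(1-w)$ and $w=w(x,t)$ is positive and convex in $x$. They are compact, and their boundaries are regular because $F$ is convex and negative at the origin. On $\{F=0\}$ we have $w\le1$ and
\[
|DF|^2=R^2\bigl(R^2|Dw|^2+4(1-w)\bigr).
\]
Let $N_x=R^2Dw/|DF|$. By \eqref{ode}, $2RR'=2hR-2(m-1)=hR-R^2a$. Substituting in \eqref{Q}, we obtain
\begin{equation}\label{QF}
\begin{split}
\mathcal QF={}&R^2(\partial_tw-\Delta w-aw)-h\bigl(R(2-w)-|DF|\bigr)\\
&-2|N_x|^2+R^2D^2w(N_x,N_x).
\end{split}
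\end{equation}
Suppose that $R|Dw|\le w$. Since $w^2+4(1-w)=(2-w)^2$, it follows that
\begin{equation}\label{aux}
0\le R(2-w)-|DF|\le R\bigl(1-\sqrt{1-w}\bigr)^2\le Rw^2,\qquad|N_x|\le\frac w{2-w}\le w.
\end{equation}
By \eqref{psi-basic} and \eqref{hyp}, we have $R|Dz|\le\eta z$ and $R^2D^2z\le\eta^2\,\mathrm{Id}$ on $\{z\le1\}$. For $w=z$, formulas \eqref{QF} and \eqref{aux} therefore give $\mathcal QF\le0$.

Now let $w=\phi(z)=z/(1-Kz)$. Then $z\phi'=w(1+Kw)$ and $z^2\phi''=2Kw^2(1+Kw)$. As $1+Kw\le1/\eta$, we have $R|Dw|\le w$. Also $R^2a\ge m-\frac54\ge\frac34$, so
\[
R^2(\partial_tw-\Delta w-aw)=R^2a(z\phi'-\phi)-R^2\phi''|Dz|^2\ge Kw^2(R^2a-2\eta)\ge\frac K2w^2.
\]
Using $D^2w\ge0$ and $hR\le m-\frac34$, we conclude that
\[
\mathcal QF\ge\Bigl(\frac K2-hR-2\Bigr)w^2\ge0.\qedhere
\]
\end{proof}

\begin{prop}[Control of the approximating flows]\label{prop:trap}
There are $\eps$ and $S_*$, depending only on $n,k,p$, with the following property. If $T\le0$ and $S\ge S_*$ on $[t_*,T]$, then $\Omega^-_t\subset\Omega_t\subset\Omega^+_t$ on $[t_*,T]$. Moreover, $L=L(S(t),t)$ satisfies $L\ge1$ and
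\begin{equation}\label{control}
B^k_{L/2}\times B^m_{R/2}\subset\Omega_t\subset B^k_{2L}\times B^m_R,\qquad R\asymp L^{-\alpha},\qquad-S'\asymp L^{2\alpha},
\end{equation}
with constants depending only on $n$.
\end{prop}

\begin{proof}
Fix $\delta\le\frac12$ so that the bound in \eqref{product} is at most $\frac18$. Take $S_*$ large; in particular $z(0,t)\le e^{-S_*}<\eta$. Consider a time at which $S\ge S_*$ and $\Omega^-_t\subset\Omega_t\subset\Omega^+_t$. By \eqref{front},
\[
(1-\delta)(B^k_L\times B^m_R)\subset\Omega_t\subset B^k_{(1+\delta)L}\times B^m_R.
\]
The volume constraint gives $R\asymp L^{-\alpha}$. By \eqref{SL}, increasing $S_*$ makes $L$ large, independently of $\eps$. So we may assume that $L\ge1$ and $R\le\delta L$. Then \eqref{product} yields $|hR-(m-1)|\le\frac18$. In particular $a\asymp R^{-2}$, and \eqref{control} holds.

On $\{z\le1\}\subset B^k_{2L}$, Lemma~\ref{lem:psi}(c) and the inequality $p-1\le\alpha$ give
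\[
R^2\Delta z\le C\eps^2L^{2(p-1-\alpha)}z\le C\eps^2z.
\]
We fix $\eps$ so that $C\eps^2\le\eta^2/2$.

Thus, at any time when the inclusions hold, both inequalities in \eqref{hyp} are strict. They persist for a short time, and so do the inclusions by Lemma~\ref{lem:barrier}. The inclusions hold at $t_*$ and define a closed condition, so they hold throughout $[t_*,T]$.
\end{proof}

\subsection{The ancient limit and its growth}

\begin{proof}[Proof of Theorem~\ref{thm:family}{\rm(a)} and {\rm(b)}]
Since $2\alpha\le p$, estimates \eqref{SL} and \eqref{control} show that
\begin{equation}\label{Sode}
cS^{2\alpha/p}\le-S'\le C(1+|t|)(S+1+|t|)
\end{equation}
as long as $S\ge S_*$.

Fix $t_*$, and let $I$ be the set of $S_0$ for which $S>S_*$ on all of $[t_*,0]$. This set is open, by continuous dependence of the flow on its initial data. By \eqref{Sode}, it contains all large $S_0$ and no $S_0$ close to $S_*$. Choose $S_0=\inf I$. Then $S\ge S_*$ on $[t_*,0]$, with equality somewhere. As $S$ is strictly decreasing, $S(0)=S_*$.

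Gronwall's inequality, applied backwards from $t=0$, gives $S\le Ce^{Ct^2}$ with $C$ independent of $t_*$. Hence $S$, $L$, $R$ and $1/R$ are uniformly bounded on bounded time intervals, and so are $h$, $S'$ and $R'$. Let $t_*\to-\infty$. By Lemma~\ref{lem:compact}, a subsequence converges to a convex ancient solution $M^f_t$. The functions $R$ and $S$ also subconverge, and Proposition~\ref{prop:trap} and \eqref{Sode} pass to the limit on $(-\infty,0]$.

The lower bound in \eqref{Sode} implies
\begin{equation}\label{Slow}
S\ge c|t|^{p/(p-2\alpha)}\quad\text{if }p>2\alpha,\qquad\qquad S\ge ce^{c|t|}\quad\text{if }p=2\alpha.
\end{equation}
So $L\to\infty$ and $R\to0$ as $t\to-\infty$. By \eqref{control}, the axis is $\R^k\times\{0\}$ and the diameter is comparable to $L$. This proves (a). The bound $\log L\le Ct^2$ for $t\ll0$ follows from \eqref{SL}, and settles (b) when $p=2$.

Let $p<2$. Recall that $S\le CL^p$ and $p-2\alpha\le2-p$. Then \eqref{Slow} gives $|t|\le CL^{2-p}$ and $|t|=o(L^p)$. Lemma~\ref{lem:psi}(b), with $\zeta=\eps L$ and a small fixed $\vartheta$, now yields $S\ge cL^p$ for $t\ll0$. Thus $S\asymp L^p$ and $-S'\asymp S^{2\alpha/p}$. Integration proves (b).
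\end{proof}

\subsection{Recovery of the caloric function}

\begin{proof}[Proof of Theorem~\ref{thm:family}{\rm(c)}]
Let $\rho$ be the radius function of $M^f_t$, as in Section~\ref{sec:sym}. For fixed $x$, the function $\psi_f(x,t)$ is bounded for $t\le0$. The barriers give $\rho^2=R^2(1-z+O(z^2))$ as $t\to-\infty$. Setting $U(x,t)=\psi_f(x,t)-\psi_f(0,t)$, we obtain
\begin{equation}\label{expansion}
\rho(0,t)^2-\rho(x,t)^2=R^2e^{-S}\bigl(U(x,t)+O(e^{-S})\bigr).
\end{equation}

Suppose that $\Phi(M^f_t)=M^g_{t+\tau}$. Exchanging $f$ and $g$ if necessary, we may assume $\tau\le0$. The isometry preserves the axis, so $\Phi(x,y)=(Ox+x_0,O'y)$. Put $\tilde\psi(x,t)=\psi_g(Ox+x_0,t+\tau)$. This function is given by the integral defining $\psi_f$, with $f$ replaced by
\[
\tilde g(\xi)=g(O\xi)\,e^{\eps\langle O\xi,x_0\rangle+\eps^2\tau|\xi|^2}.
\]
The left side of \eqref{expansion} has a second expansion of the same form, with $\tilde U=\tilde\psi-\tilde\psi(0,\cdot)$ and functions $\tilde R,\tilde S$. Multiply the first expansion at $x$ by the second at another point $x'$, and compare with the product in which $x$ and $x'$ are exchanged. This gives
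\[
J(t):=U(x,t)\tilde U(x',t)-\tilde U(x,t)U(x',t)=O(e^{-S}+e^{-\tilde S}).
\]

By \eqref{Slow}, $J$ decays faster than any exponential as $t\to-\infty$. The integral formulas show that $J$ extends to a bounded holomorphic function on $\{\operatorname{Re}t<0\}$, continuous up to the boundary. For $\Lambda>0$, apply the Phragm\'en--Lindel\"of principle to $e^{-\Lambda t}J(t)$, first in the two quadrants and then in the half-plane. We obtain $|J(t)|\le e^{\Lambda\operatorname{Re}t}\sup|J|$ for every $\Lambda$. Hence $J\equiv0$.

At $t=0$, neither $U$ nor $\tilde U$ vanishes identically. So $U(\cdot,0)=\gamma\tilde U(\cdot,0)$ for a constant $\gamma$. Differentiating in $x$ and using the injectivity of the Laplace transform, we find $f=\gamma\tilde g$ on the unit ball. On the annulus $\frac12<|\xi|<1$, both $f$ and $g\circ O$ equal one. This forces $\gamma=1$, $x_0=0$ and $\tau=0$, and then $f=g\circ O$.
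\end{proof}

\section{Exponential growth in the borderline dimension}\label{sec:border}

Let $k=m\ge2$. Constants in this section depend only on $n$. As in the construction of ancient ovals \cite{HH}, we start from long capped cylinders. Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi(1)=1$. For large $L_0$, let
\[
\Omega_0=\Bigl\{(x,y):|y|^2\le r_0^2\Bigl(1-\chi\Bigl(\frac{|x|-L_0+r_0}{r_0}\Bigr)\Bigr)\Bigr\},
\]
where $r_0<L_0/2$ is chosen to make the volume one. The resulting flow is $O(k)\times O(m)$-invariant.

Put $L(t)=\max_{M_t}|x|$ and $r(t)=\max_{M_t}|y|$. Then
\[
\tfrac12(B^k_L\times B^m_r)\subset\Omega_t\subset B^k_L\times B^m_r.
\]
The flow converges to a sphere, so there is a first time $T$ at which $L=2r$. On $[0,T]$, monotonicity of the intrinsic volumes gives
\begin{equation}\label{border-sizes}
rL\asymp1,\qquad r\Ar\asymp1,\qquad0<h\le C/r.
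\end{equation}
We can therefore fix a small $c_0>0$ so that the nonincreasing function $\lambda=c_0\Ar$ satisfies
\begin{equation}\label{lambda}
\lambda r\le\tfrac12,\qquad4h\lambda^2r^3\le1\qquad\text{on }[0,T].
\end{equation}

In what follows we write $x,y$ for $|x|,|y|$. The profile curve runs from $(0,r)$ to $(L,0)$, with arclength $s$ and outward normal $(\sin\theta,\cos\theta)$, where $0\le\theta\le\pi/2$. The principal curvatures are $\kappa=\partial_s\theta$, $\sin\theta/x$ and $\cos\theta/y$, with multiplicities $1$, $k-1$ and $m-1$. Set $\varphi=r-y$. By convexity, $\varphi\le x\tan\theta$.

\begin{prop}[Preservation of steepness]\label{prop:steep}
For $t\in[0,T]$ and $x>0$,
\[
P:=\sin\theta-g\varphi\ge0,\qquad\text{where}\quad g=\lambda-\frac kx.
\]
\end{prop}

\begin{proof}
The initial profile is horizontal for $x\le L_0-r_0$. Hence $\varphi\le r\min\{1,\tan\theta\}\le2r\sin\theta$ at $t=0$, and $P\ge0$ initially.

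From \eqref{flow}, \eqref{evol} and \eqref{rprime} we compute
\begin{align*}
(\partial_t-\Delta)\sin\theta&=\Bigl(\kappa^2+\frac{(m-1)\cos^2\theta}{y^2}-\frac{(k-1)\cos^2\theta}{x^2}\Bigr)\sin\theta,\\
(\partial_t-\Delta)\varphi&\le h(1-\cos\theta)+\frac{(m-1)\varphi}{ry},\\
(\partial_t-\Delta)g&\le\frac{kh\sin\theta}{x^2}-\frac{k(k-1-2\cos^2\theta)}{x^3}.
\end{align*}
Also, $\langle\nabla g,\nabla\varphi\rangle=k\sin\theta\cos\theta/x^2$.

Consider a point where $P<0$. There $g,\varphi>0$, $x>k/\lambda$ and $\sin\theta<g\varphi\le\lambda\varphi\le\frac12$. In particular $y>0$. The formulas above give $(\partial_t-\Delta)P\ge I_1+I_2-I_3$, where
\begin{align*}
I_1&=(m-1)\Bigl(\frac{\sin\theta\cos^2\theta}{y^2}-\frac{g\varphi}{ry}\Bigr),\\
I_2&=\bigl(2k-(k-1)\cos\theta\bigr)\frac{\sin\theta\cos\theta}{x^2}+k(k-1-2\cos^2\theta)\frac{\varphi}{x^3},\\
I_3&=gh(1-\cos\theta)+\frac{kh\varphi\sin\theta}{x^2}.
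\end{align*}

Since $k\ge2$, we have $k(k-1-2\cos^2\theta)\ge-2\cos^2\theta$. With $\varphi\le x\tan\theta$, this gives $I_2\ge0$. Next, $1-\cos\theta\le\sin^2\theta\le\lambda^2\varphi^2$ and $k/x^2\le\lambda^2$, so $I_3\le2h\lambda^2g\varphi^2$. Finally, substitute $\sin\theta=P+g\varphi$ in $I_1$ and use
\[
r\cos^2\theta-y=\varphi-r\sin^2\theta\ge(1-\lambda^2r^2)\varphi\ge\varphi/2.
\]
Since $P<0$, we obtain
\[
I_1\ge\frac{(m-1)\cos^2\theta}{y^2}P+\frac{g\varphi^2}{2r^3}\ge|A|^2P+\frac{g\varphi^2}{2r^3}.
\]
By \eqref{lambda}, it follows that $(\partial_t-\Delta)P\ge|A|^2P$ on $\{P<0\}$. This set stays away from $\{x=0\}$, and $|A|$ is bounded on $[0,T]$. The maximum principle shows that it is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:border}]
Along the profile curve, $\int\kappa\,ds=\pi/2$ and $\int\sin\theta\,ds=r$. Where $x\ge2k/\lambda$, Proposition~\ref{prop:steep} gives $\varphi\le(2/\lambda)\sin\theta$. The rest of the curve has length at most $2k/\lambda+r$. Since $\lambda r\asymp1$, it follows that $\int\varphi\,ds\le Cr^2$. Now
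\[
\Bigl|H-\frac{m-1}r\Bigr|\le\kappa+(k-1)\frac{\sin\theta}x+(m-1)\frac{\varphi+r\sin\theta}{ry}.
\]
The area element is a constant times $x^{k-1}y^{m-1}ds$. Using $k=m\ge2$, $r\le L$ and \eqref{border-sizes}, we find
\[
\int_{M_t}|H-h|\,d\mu_t\le2\int_{M_t}\Bigl|H-\frac{m-1}r\Bigr|\,d\mu_t\le CL^{k-1}r^{m-1}\le C.
\]
The moment $\mathcal I(t)=\int_{\Omega_t}x^2$ is comparable to $L^2$, and
\[
|\mathcal I'|=\Bigl|\int_{M_t}x^2(h-H)\,d\mu_t\Bigr|\le CL^2\le C\mathcal I.
\]
As $L(T)\asymp1$, we conclude that $L(t)\le Ce^{C(T-t)}$ on $[0,T]$. In particular, $T\to\infty$ as $L_0\to\infty$.

Translate time so that $T=0$, and apply Lemma~\ref{lem:compact} as $L_0\to\infty$. The limit is an $O(k)\times O(k)$-invariant convex ancient solution. It satisfies \eqref{border-sizes} and $2r\le L\le Ce^{C|t|}$ for $t\le0$. It is not a sphere, because $L(0)=2r(0)$. By Lemma~\ref{lem:area} and \eqref{border-sizes}, $r\to0$ and $L\to\infty$ as $t\to-\infty$, so its axis is $\R^k\times\{0\}$. The exponential lower bound for the diameter is Theorem~\ref{thm:main}(d).
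\end{proof}

\end{document}
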